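\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\al}{\alpha}
\newcommand{\ba}{\bar\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Threshold of blowup for the quadratic wave equation]{On the threshold of blowup for the supercritical quadratic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the threshold of singularity formation for the quadratic wave equation in all sufficiently high dimensions. We consider one-parameter families of analytic data modeled on ellipsoids of arbitrary aspect ratio, and prove that each family has a critical parameter. On one side of it, solutions blow up with the ODE profile. Just on the other side, they stay smooth in a fixed neighborhood of the critical singular point. The critical solution becomes round: however aspherical the data are, it converges to the radial self-similar solution found by Csobo, Glogi\'c and Sch\"orkhuber. Near-critical solutions obey a power law whose exponent depends only on the dimension. For an explicit radial family, we also show that slightly subcritical solutions are global and decay.
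\end{abstract}
\maketitle

\section{Introduction}

We consider the equation
\begin{equation}\label{NLW}
(\partial_t^2-\Delta_x)u(t,x)=u(t,x)^2,\qquad x\in\R^d,
\end{equation}
in the energy supercritical range $d\ge7$. Small data lead to global solutions, whereas the ODE solution $6/(T-t)^2$ describes a stable mechanism of blowup. Numerical work on supercritical power nonlinearities \cite{BCT,GMS} suggests that the transition between these regimes is universal, as in Choptuik's critical collapse \cite{Cho}. Along a one-parameter family of data, the borderline solution should converge to a self-similar solution that does not depend on the family. Nearby solutions should obey a power law with a universal exponent.

Csobo, Glogi\'c and Sch\"orkhuber \cite{CGS} found a candidate for this critical solution in closed form. With $d_0=\sqrt{6(d-1)(d-6)}$, $a_d=-\frac{2d_0}{5d}$ and $c_d=\frac{3d-18+d_0}{30d}$, it can be written as
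\begin{equation}\label{ustar}
u^*(t,x)=F_d\Big(t,\frac{|x|^2}{2d}\Big),\qquad
F_d(t,s)=\frac{a_d}{s+c_dt^2}+\frac{24c_d(c_d+\frac1{2d})t^2}{(s+c_dt^2)^2}.
\end{equation}
They proved its co-dimension one stability for $d=9$ and conjectured that it plays an important role in the threshold dynamics. This raises two questions. Does $u^*$ separate blowup from regularity? And is it universal, in the sense that it attracts threshold solutions which start with a completely different shape? We answer both questions affirmatively in high dimensions, for data modeled on ellipsoids with no restriction on the aspect ratio.

\subsection{Main results}
\subsubsection{Preliminaries}
As $d\to\infty$, the coefficients in \eqref{ustar} converge at the rate $1/d$ to those of
\[
F(t,s)=\frac{a}{s+ct^2}+\frac{24c^2t^2}{(s+ct^2)^2},\qquad c=\frac{3+\sqrt6}{30},\quad a=\frac65-12c .
\]
We write $\mb F(s)=(F,\partial_tF)(-1,s)$ and define $\mb F_d$ in the same way.

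A \emph{frame} is a vector $\al\in(0,\infty)^d$ with $\sum_i\al_i=1$. It determines the variables
\[
z_i=\tfrac12\al_ix_i^2,\qquad s=z_1+\dots+z_d ,
\]
so the level sets of $s$ are ellipsoids. The round frame is $\ba=(\frac1d,\dots,\frac1d)$. For a homogeneous polynomial $f_n(z)$ of degree $n$, let $|f_n|$ be the least $C$ such that each coefficient of $f_n$ is bounded in modulus by the corresponding coefficient of $Cs^n$. The power series $f=\sum f_n$ with
\[
\|f\|_r:=\sum_{n\ge0}|f_n|r^n<\infty
\]
form a Banach algebra $X_r$ of functions on $\{\sum|z_i|\le r\}$. We put $\mb X_r=X_r\times X_r$ and fix $R=\frac1{25}$, so that $3R<c$. Finally, $\mc C_T=\{(t,x):0\le t<T,\ |x|\le T-t\}$.

\subsubsection{Universality at the threshold}
\begin{theorem}\label{main}
There are absolute constants $\varepsilon_0,\beta_0>0$ and numbers $\la_d=2+O(1/d)$ with the following property. Let $d\ge1/\varepsilon_0$ and let $\al$ be a frame with $\max_i\al_i\le\varepsilon_0$. Let $\beta\mapsto\mb f_\beta$ be a real curve with norm at most $\varepsilon_0$ in $C^1([-\beta_0,\beta_0],\mb X_{2R})$, and let $u_\beta$ solve Eq.~\eqref{NLW} with
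\begin{equation}\label{data}
(u_\beta,\partial_tu_\beta)(0,\cdot)=\mb F(s+\beta)+\mb f_\beta(z).
\end{equation}
Then there are $\beta_*\in(-\beta_0,\beta_0)$, $T_*>0$ and $\varrho>0$ such that the following holds.
\begin{enumerate}
\item[(i)] For $-\beta_0\le\beta<\beta_*$ there is $T_\beta<T_*$ such that $u_\beta\in C^\infty(\mc C_{T_\beta})$ and
\[
\theta^2u_\beta(T_\beta-\theta,\theta\,\cdot)\to6\quad\text{in }C^\infty(\overline{\mathbb B_1})\text{ as }\theta\to0^+ .
\]
\item[(ii)] The critical solution $u_{\beta_*}$ belongs to $C^\infty(\mc C_{T_*})$ and
\[
\theta^2u_{\beta_*}(T_*-\theta,\theta\,\cdot)\to u^*(-1,\cdot)\quad\text{in }C^\infty(\overline{\mathbb B_1})\text{ as }\theta\to0^+ .
\]
\item[(iii)] For $\beta_*<\beta<\beta_*+\varrho$, the solution $u_\beta$ is smooth and bounded on $\mc C_{T_*+\varrho}$.
\item[(iv)] In cases \textup{(i)} and \textup{(iii)}, respectively, and with constants depending on the family,
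\[
T_*-T_\beta\simeq(\beta_*-\beta)^{1/\la_d},\qquad \sup_{\mc C_{T_*+\varrho}}|u_\beta|\simeq(\beta-\beta_*)^{-2/\la_d}.
\]
\end{enumerate}
\end{theorem}

The data \eqref{data} are defined on the ellipsoid $\{s\le2R\}$. It contains the bases of all the cones above, so the data may be extended with compact support. For an explicit radial family we obtain a global statement.

\begin{theorem}\label{global}
For every sufficiently large $d$ there is $\varrho>0$ such that the solution of Eq.~\eqref{NLW} with data $\mb F_d(\frac{|x|^2}{2d}+\beta)$ on $\R^d$ behaves as follows. For $-\varrho<\beta<0$ it blows up as in \textup{(i)}. For $\beta=0$ it equals $u^*(t-1,x)$. For $0<\beta<\varrho$ it is smooth on $[0,\infty)\times\R^d$ and tends to zero uniformly as $t\to\infty$.
\end{theorem}

\begin{remark}\textit{Shape of the data.}
There is no lower bound on the $\al_i$. For instance, if $k<d$ is large, then $\al$ can be arbitrarily close to $(\frac1k,\dots,\frac1k,0,\dots,0)$. The closure of our class of data thus contains the $k$-dimensional solution $u^*$, extended trivially to $\R^d$, which blows up on a plane with a cylindrical profile. Statement (ii) is therefore not a local stability result for $u^*$. It is closer in spirit to Huisken's theorem \cite{Hui} that convex surfaces become round under mean curvature flow.
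\end{remark}

\begin{remark}\textit{What is not proved.}
We do not compute $\varepsilon_0$, and we say nothing about low dimensions such as $d=7$ or $d=9$. The perturbations $\mb f_\beta$ are analytic and even in each $x_i$. For non-radial families, (iii) is a local statement, and singularities outside $\mc C_{T_*+\varrho}$ are not excluded.
\end{remark}

\subsection{Related results}
Stability of ODE blowup is known in all dimensions, see \cite{DS,Ost}. Co-dimension one stability of $u^*$ was proved for $d=9$ in \cite{CGS} and for $d=7$ in \cite{CDGMS}, and the cubic analogue for $d=7$ is due to \cite{GS}. These works do not describe the solutions on the two sides of the stable manifold. In the energy critical case, such a description near the ground state is given in \cite{KNS}. Forward stability of self-similar solutions is studied in \cite{SSW}.

In gravitational collapse, the role of asphericity has been investigated numerically. Small non-spherical perturbations of the Choptuik solution decay \cite{MG}, while large ones have been observed to grow \cite{CHLP,Bau}; see \cite{GHM} for a review. Thus (ii) cannot be taken for granted. We know of no earlier proof that threshold solutions of a supercritical wave equation become radial starting from strongly non-radial data.

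Our method builds on two earlier observations. Rozali and Way \cite{RW} noted that the radial wave equation becomes parabolic as $d\to\infty$, with the roles of space and time exchanged. For the cubic equation, Glogi\'c, Maliborski and Sch\"orkhuber \cite{GMS} derived the limiting spectral ODE, found its eigenvalue $2$, and proposed a perturbative treatment of large $d$. The renormalization viewpoint goes back to \cite{BK,KHA}, and the analysis of spectral ODEs through recurrences follows \cite{CDG,CGS}. We also use Kingman's radial convolution \cite{Kin} and a frequency-space version of Alinhac's ghost weight \cite{Ali}. The main additional ingredients are a modulation of the frame, which is shown to drift to $\ba$, and a global estimate with sublinear loss in the dimension.

\subsection{Notation}
We write $\mb u(t)=(u,\partial_tu)(t,\cdot)$, $\Box=\partial_t^2-\Delta$ and $\jb y=(1+y^2)^{1/2}$. The ball of radius $r$ about the origin is $\mathbb B_r$. The norms of $\ell^q$ on $\R^d$ are $|\cdot|_q$, and $\|\cdot\|=\|\cdot\|_R$. The functions of $s$ alone form a subspace $\mb X_r^\circ\subset\mb X_r$ that does not depend on $d$. The Cauchy data of $\partial_sF$ and $\partial_tF$ at $t=-1$ are denoted by $\mb F_s$ and $\mb F_t$. Unless stated otherwise, constants are independent of $d$, the frame and the data.

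\section{The threshold problem in similarity coordinates}

In the variables $z$, Eq.~\eqref{NLW} reads
\begin{equation}\label{eq}
\partial_t^2u=\Delta_\al u+u^2,\qquad \Delta_\al=D_\al+2\sum_i\al_iz_i\partial_{z_i}^2,\qquad D_\al=\sum_i\al_i\partial_{z_i}.
\end{equation}
For small $|\al|_\infty$ we regard it as a perturbation of
\begin{equation}\label{lim}
\partial_t^2u=D_\al u+u^2 .
\end{equation}
On functions of $s$ we have $D_\al=\partial_s$, and letting $d\to\infty$ in \eqref{ustar} shows that $F$ solves Eq.~\eqref{lim}. So does $F(t,s+b)$ for every $b$, and this extra symmetry is the source of the threshold. For $b<0$ the translate blows up like the ODE solution, while for $b>0$ it is regular on $\{s\ge0\}$ for all times. However, $F$ solves Eq.~\eqref{lim} in \emph{every} frame, so the limit equation does not select a shape.

We use similarity coordinates at discrete times. Let
\[
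\Lambda_\theta(f_1,f_2)(z)=\big(\theta^2f_1(\theta^2z),\ \theta^3f_2(\theta^2z)\big),
\]
which corresponds to $x\mapsto\theta x$. Fix a small $\mu>0$. For a solution $u$ of Eq.~\eqref{eq} on $[-1,-\mu]$ we define $\mc E_\al(\mb u(-1))=\Lambda_\mu\mb u(-\mu)$, and we define $\mc E^0_\al$ likewise for Eq.~\eqref{lim}. Then $\mc E_\al^0(\mb F)=\mb F$ and $\mc E_{\ba}(\mb F_d)=\mb F_d$.

The constants are chosen in the following order: first $\mu$, then $0<b_0<b_1\ll1$, then $\beta_0$, and finally $\varepsilon_0$. Under the hypotheses of Theorem \ref{main} we prove two propositions.

\begin{proposition}\label{crit}
There are $\beta_*\in(-\beta_0,\beta_0)$, $T_*=1+O(\beta_0)$ and frames $\al^n$, with $\al^0=\al$ and $|\al^n|_\infty\le2\varepsilon_0$, such that the following holds for $\theta_n=T_*\mu^n$. Expressed in the frame $\al^n$,
\[
\Lambda_{\theta_n}\mb u_{\beta_*}(T_*-\theta_n)=\mb F+\mb v_n,\qquad\|\mb v_n\|\le\beta_0 .
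\]
Moreover, $\al^n\to\ba$ and $\mb F+\mb v_n\to\mb F_d$ exponentially, at a rate depending on $\al$.
\end{proposition}

\begin{proposition}\label{exit}
For $\beta\neq\beta_*$, let $\mb d_n=\Lambda_{\theta_n}(\mb u_\beta-\mb u_{\beta_*})(T_*-\theta_n)$, expressed in the frame $\al^n$. There are an integer $m\gtrsim_\mu\log(b_0/\beta_0)$ and a number $b$ with the sign of $\beta-\beta_*$ and $b_0\le|b|\le b_1$, such that for $0\le n\le m$
\begin{equation}\label{exitest}
\big\|\mb d_n-\big[\mb F(s+b\mu^{2(m-n)})-\mb F\big]\big\|\le C_\mu\,\Xi\,\mu^{3(m-n)/2},
\end{equation}
where $\Xi=\mu^{m/4}+\max_{k\le m}\mu^{(m-k)/2}(|\al^k|_\infty+\|\mb v_k\|)$. Furthermore, $L:=\theta_m\simeq|\beta-\beta_*|^{1/\la_d}$, with constants depending on the family.
\end{proposition}

Sections \ref{S3}--\ref{S5} contain the linear theory, and the two propositions are proved in Section \ref{S6}. Sections \ref{S7} and \ref{S8} follow the solution after the time $T_*-L$, for $b<0$ and $b>0$ respectively.

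\section{The wave evolution in high dimensions}\label{S3}

Comparison with $s^n$ gives, for homogeneous $f_n$ and $\omega\in\R^d$,
\begin{equation}\label{maj}
|D_\omega f_n|\le n|\omega|_1|f_n|,\qquad\Big|\sum_i\omega_iz_i\partial_{z_i}^2f_n\Big|\le n(n-1)|\omega|_\infty|f_n| .
\end{equation}

\begin{lemma}\label{free}
Let $\varsigma>0$, $\tau\ge0$, $r'=re^{-\varsigma\tau}$ and $8|\al|_\infty\le\varsigma^2r'$. Then the operators $\sum_j\frac{\tau^{2j}}{(2j)!}\Delta_\al^j$ and $\sum_j\frac{\tau^{2j}}{(2j+1)!}\Delta_\al^j$ map $X_r$ to $X_{r'}$ with norm at most $e^{\tau/(2\varsigma r')}$. The same holds with $D_\al$ in place of $\Delta_\al$.
\end{lemma}
\begin{proof}
By \eqref{maj}, the image of $f_n$ has norm at most $|f_n|(r')^n\cosh(\tau k_n)$, where
\[
k_n=\sqrt{n(1+2n|\al|_\infty)/r'}\le\sqrt{n/r'}+\tfrac12\varsigma n\le\frac1{2\varsigma r'}+\varsigma n .\qedhere
\]
\end{proof}

\begin{lemma}\label{finite}
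Let $0<r'<r$, and let $\bar u(t,s)$ solve Eq.~\eqref{lim} on $I=[t_0,t_1]$ with $\sup_I\|\bar{\mb u}\|_r\le K$. There are $\delta,C>0$, depending only on $r,r',|I|,K$, with the following properties.

If $|\al|_\infty,\|\mb v\|_r\le\delta$, then Eqns.~\eqref{eq} and \eqref{lim} have solutions $u$ and $u^{\lim}$ on $I$ with data $\bar{\mb u}(t_0)+\mb v$. They are holomorphic in $\mb v$, and
\[
\|\mb u^{\lim}-\bar{\mb u}\|_{r'}\le C\|\mb v\|_r,\qquad\|\mb u-\mb u^{\lim}\|_{r'}\le C|\al|_\infty .
\]
Let $\tilde u$ solve Eq.~\eqref{eq} for a second such pair $(\tilde\al,\tilde{\mb v})$, and let $h$ solve
\begin{equation}\label{lin}
\partial_t^2h=D_\al h+2\bar uh+2\big((\al-\tilde\al)\cdot z\big)\partial_s^2\bar u,\qquad\mb h(t_0)=\mb v-\tilde{\mb v}.
\end{equation}
Then
\[
\|\mb u-\tilde{\mb u}-\mb h\|_{r'}\le C\big(|\al|_\infty+|\tilde\al|_\infty+\|\mb v\|_r+\|\tilde{\mb v}\|_r\big)\big(\|\mb v-\tilde{\mb v}\|_r+|\al-\tilde\al|_1\big).
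\]
\end{lemma}
\begin{proof}
Let $r(t)=re^{-\varsigma(t-t_0)}$ with $\varsigma$ small. If $\|V(t)\|_{r(t)}$ is bounded, then Lemma \ref{free} and Gronwall's inequality show that the solution of $\partial_t^2g=\Delta_\al g+Vg+G$ obeys
\begin{equation}\label{gron}
\|g(t)\|_{r(t)}\le C\Big(\|\mb g(t_0)\|_r+\int_I\|G(t')\|_{r(t')}dt'\Big),
\end{equation}
and likewise for $D_\al$. Integrating the equation bounds $\partial_tg$ in any smaller radius. The operators in \eqref{maj} are bounded after any reduction of the radius, and we allow finitely many small reductions.

The function $g=u-\bar u$ solves the above equation with $V=2\bar u$ and $G=g^2+2(\al\cdot z)\partial_s^2\bar u$. The contraction principle gives $u$, its holomorphic dependence on $\mb v$, and $g=O(|\al|_\infty+\|\mb v\|_r)$. The same argument gives $u^{\lim}$, and \eqref{gron} bounds $u-u^{\lim}$.

Next, $g=u-\tilde u$ solves the equation with $V=u+\tilde u$ and $G=(\Delta_\al-\Delta_{\tilde\al})\tilde u$. Hence $g=O(\|\mb v-\tilde{\mb v}\|_r+|\al-\tilde\al|_1)$. The entries of $\al-\tilde\al$ sum to zero, so $(\Delta_\al-\Delta_{\tilde\al})\bar u$ is the source in \eqref{lin}. Thus $g-h$ has zero data and solves the linear equation in \eqref{lin} with the source
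\[
(\Delta_\al-D_\al)g+(u+\tilde u-2\bar u)g+(\Delta_\al-\Delta_{\tilde\al})(\tilde u-\bar u).
\]
One more application of \eqref{gron} finishes the proof.
\end{proof}

With $\bar u=F$, $r=3R\mu^2$ and $r'=2R\mu^2$, we see that $\mc E_\al$ maps a neighborhood of $\mb F$ in $\mb X_R$ to $\mb X_{2R}$. For small $|\al|_\infty$, the region $\{s\le2R\mu^2\}$ contains $\mathbb B_{20}$. Iterating $\mc E_\al$ therefore produces classical solutions of Eq.~\eqref{NLW} on a neighborhood of the backward light cone, where they are unique by finite speed of propagation.

\section{Spectral analysis for perturbations around $\mb F$}\label{S4}

A \emph{mode} is a non-zero solution $|t|^{-2-\la}f(s/t^2)$ of $\partial_t^2h=\partial_sh+2Fh$ with $f$ holomorphic near zero. Its profile satisfies
\[
\mc T_\la f:=(2y\partial_y+\la+2)(2y\partial_y+\la+3)f-f'-2F(-1,y)f=0 .
\]
Put $\varkappa=1/c=30-10\sqrt6=5.505\ldots$, so that $\varkappa^2=60\varkappa-300$. For $g=\sum g_ny^n$, the coefficient of $y^n$ in $\varkappa(y+c)^4\mc T_\la[(y+c)^{-3}g]$ is
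\begin{equation}\label{rec}
-(n+1)g_{n+1}+B_ng_n+\varkappa C_ng_{n-1},
\end{equation}
where $g_{-1}=0$ and, with $\nu=2n+\la$,
\[
B_n=(\nu+2)(\nu+3)-24-\varkappa\big(n-\tfrac35\big),\qquad C_n=(\nu-5)(\nu-6).
\]

\begin{proposition}\label{modes}
The only modes with $\Re\la\ge0$ are the multiples of $\partial_sF$, with $\la=2$, and of $\partial_tF$, with $\la=1$. For their profiles $f$, the equation $\mc T_\la\tilde f+(\partial_\la\mc T_\la)f=0$ has no solution holomorphic near zero.
\end{proposition}
\begin{proof}
Let $g_n(\la)$ be the sequence with $g_0=1$ for which \eqref{rec} vanishes. We have
\begin{gather*}
B_0=\la^2+5\la-18+\tfrac35\varkappa,\quad B_1=\la^2+9\la-4-\tfrac25\varkappa,\quad B_2=\la^2+13\la+18-\tfrac75\varkappa,\\
C_1=(\la-3)(\la-4),\quad C_2=(\la-1)(\la-2),\quad C_3=\la(\la+1),
\end{gather*}
and
\[
2g_2=B_0B_1+\varkappa C_1=C_2P,\qquad P=\la^2+17\la+72+\tfrac65\varkappa .
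\]
Hence $g_n=C_2h_n$ for $n\ge2$. Here the $h_n$ are polynomials with $2h_2=P$ and $6h_3=B_2P+2\varkappa B_0$, and they satisfy the recurrence for $n\ge3$. We claim that
\begin{equation}\label{grow}
(n+1)|h_{n+1}|>|C_{n+1}||h_n|\qquad(n\ge2,\ \Re\la\ge0).
\end{equation}

For $n=2$ it suffices to show that $|C_3|+2\varkappa|B_0/P|<|B_2|$. For imaginary $\la$ and $Y=|\la|^2$ we have $|C_3|\le Y+\frac12$ and
\[
|B_0|^2\le Y^2+55Y+217,\quad|P|^2\ge Y^2+131Y+6000,\quad|B_2|^2\ge Y^2+148Y+105 .
\]
If $Y\le1$, then $|B_0/P|<\frac14$, so the left side is less than $5$, while $|B_2|>10$. If $Y\ge1$, the left side is at most $Y+11.6$, while $|B_2|\ge Y+12$. The polynomials $P$ and $B_2$ have no zeros with $\Re\la\ge0$. So $|C_3/B_2|+2\varkappa|B_0/(PB_2)|$ is bounded and subharmonic there, and the Phragm\'en--Lindel\"of principle extends the inequality to the half-plane.

Let $n\ge3$ and $\nu=\xi+i\zeta$, where $\xi\ge2n$. As $B_n$ is a monic quadratic in $\nu$ with real roots,
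\[
|B_n|\ge\xi^2+5\xi-18-\varkappa(n-\tfrac35)+\zeta^2,\qquad|C_{n+1}|\le\xi^2-7\xi+\tfrac{25}2+\zeta^2 .
\]
Therefore $|B_n|-|C_{n+1}|\ge24n-\frac{61}2-\varkappa(n-\frac35)>\varkappa n$. Given \eqref{grow} for $n-1$, the recurrence yields $(n+1)|h_{n+1}|\ge(|B_n|-\varkappa n)|h_n|$, and \eqref{grow} follows by induction.

By \eqref{grow}, $\sum h_ny^n$ has radius of convergence zero. A mode therefore requires $C_2=0$. For $\la\in\{1,2\}$, every formal solution of the second equation has $(y+c)^3\tilde f$ equal to a non-zero multiple of $\partial_\la g$ plus a multiple of $g$. Its coefficients with $n\ge2$ are a non-zero multiple of $h_n$, so it diverges.
\end{proof}

The next lemma provides the sign that makes threshold solutions round.

\begin{lemma}\label{sign}
Let $\gamma_0\in\R$. If $\partial_t^2\phi=\partial_s\phi+2F\phi+\partial_s^2F$ has a solution of the form
$\phi=\gamma_0\log|t|\,\partial_sF+t^{-4}f(s/t^2)$ with $f$ holomorphic near zero, then $\gamma_0>0$.
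\end{lemma}
\begin{proof}
We evaluate at $\la=2$ and $t=-1$. The equation is $\mc T_\la f=\gamma_0(\partial_\la\mc T_\la)\partial_sF+\partial_s^2F$. We have $(y+c)^3\partial_sF=-kg$ with $k=ac+48c^2>0$. Also $(y+c)^4\partial_s^2F=\sigma_0+\sigma_1y$, with $\sigma_0=2ac+144c^2>4$ and $\sigma_1=2a>-2$.

Let $g^\sharp$ be the formal solution for this source with $g_0^\sharp=0$. Since $B_1>15$, $B_2>0$ and $C_2=0$,
\[
2g^\sharp_2=-\varkappa(B_1\sigma_0+\sigma_1)<0,\qquad3g_3^\sharp=B_2g_2^\sharp<0 .
\]
The coefficients of $(y+c)^3f$ with $n\ge2$ are $g_n^\sharp+\gamma_0kh_n$, and $h_2,h_3>0$. If $\gamma_0\le0$, those with $n=2,3$ are negative. Now $B_n,C_n>0$ for $n\ge3$, so all later coefficients are negative, with ratios at least $B_n/(n+1)\to\infty$. This contradicts the convergence of the series.
\end{proof}

\section{Bounds for the linearized time-evolution}\label{S5}

In Sections \ref{S5} and \ref{S6}, dependence of constants on $\mu$ is always indicated. Let $\mc S_\al(\mu)\mb v=\Lambda_\mu\mb h(-\mu)$, where $\partial_t^2h=D_\al h+2Fh$ and $\mb h(-1)=\mb v$. Its restriction $\mc S(\mu)$ to functions of $s$ depends on neither $\al$ nor $d$.

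\begin{lemma}\label{dich}
There are $\eta\in(0,1)$ and linear functionals $p_1,p_2$, continuous on each $\mb X_r^\circ$, such that for $\mu\le\frac14$
\[
\big\|\mc S(\mu)\mb v-\mu^{-2}p_2(\mb v)\mb F_s-\mu^{-1}p_1(\mb v)\mb F_t\big\|_{2R}\le C\mu^\eta\|\mb v\|_{R/2}.
\]
The pair $(p_2,p_1)$ is dual to $(\mb F_s,\mb F_t)$.
\end{lemma}
\begin{proof}
By \eqref{gron}, $\mc S(\mu)$ maps $\mb X_r^\circ$ to $\mb X^\circ_{r'}$ whenever $r'<c$ and $r'\mu^2<r$. So the $\mc S(\mu)$ with $0<\mu<1$ form a strongly continuous multiplicative semigroup of compact operators on $\mb X_R^\circ$.

The spectral subspace of $\mc S(\frac12)$ for the eigenvalues of modulus at least one is finite-dimensional and invariant. On it, $\mc S(\mu)=\mu^{-B}$ for a matrix $B$ with spectrum in $\{\Re\la\ge0\}$. Eigenvectors of $B$ are the data of modes, and a Jordan chain would solve the second equation in Proposition \ref{modes}. Hence the subspace is spanned by $\mb F_s$ and $\mb F_t$, and $p_2,p_1$ are the coordinates of the spectral projection. On the complement the spectral radius is less than one, which gives the estimate in $\mb X_R^\circ$. The gain of radius noted above gives the remaining claims.
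\end{proof}

For $\mb v\in\mb X_R$, we restrict to the line $z=s\al$ and set
\[
p^\al_i(\mb v)=p_i\big(\mb v(s\al)\big),\qquad q^\al_j(\mb v)=p_2\big([(\partial_{z_j}-D_\al)\mb v](s\al)\big),
\]
\[
M_\al\mb v=\mu^{-2}p_2^\al(\mb v)\mb F_s+\mu^{-1}p_1^\al(\mb v)\mb F_t .
\]
By \eqref{maj}, the functionals $p_i^\al$ and $q_j^\al$ are uniformly bounded, and they are Lipschitz in $\al$ with respect to $|\cdot|_1$. Moreover, $\al\cdot q^\al=0$, and $q^\al$ vanishes on functions of $s$.

\begin{proposition}\label{linear}
For $\mu\le\frac14$ we have, in $\mb X_{2R}$,
\begin{equation}\label{Sexp}
\mc S_\al(\mu)\mb v=M_\al\mb v+(q^\al(\mb v)\cdot z)\mb F_s+O(\mu^\eta\|\mb v\|).
\end{equation}
If $\partial_t^2h=D_\al h+2Fh+2(\omega\cdot z)\partial_s^2F$ and $\mb h(-1)=0$, then
\begin{equation}\label{drift}
\Lambda_\mu\mb h(-\mu)=-\gamma\,(\omega\cdot z)\mb F_s+O(|\omega|_\infty)+O_\mu(|\al|_\infty|\omega|_1),
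\end{equation}
where $\gamma=2\gamma_0\log\frac1\mu$ and $\gamma_0>0$ is an absolute constant.
\end{proposition}
\begin{proof}
Taylor expansion in the direction $\al$ gives $\mb v=\sum_{k,j}s^k\mb g_{k,j}$, where
\[
\mb g_{k,j}(z)=\tfrac1{k!}(D_\al^k\mb v_{k+j})(z-s\al).
\]
This polynomial is homogeneous of degree $j$, is annihilated by $D_\al$, and satisfies $|\mb g_{k,j}|\le2^j\binom{k+j}k|\mb v_{k+j}|$. Hence $\sum|\mb g_{k,j}|(R/2)^k(R/4)^j\le\|\mb v\|$.

The components of $\mb g_{k,j}$ commute with the evolution, and the rescaling multiplies them by $\mu^{2j}$. We apply Lemma \ref{dich} to each $s^k$. The terms with $j=0$ give $M_\al\mb v+O(\mu^\eta\|\mb v\|)$. Those with $j=1$ give $(q^\al(\mb v)\cdot z)\mb F_s+O(\mu\|\mb v\|)$. The rest is bounded by $C\mu^{-2}(8\mu^2)^2\|\mb v\|$. This proves \eqref{Sexp}.

For \eqref{drift}, write $\omega\cdot z=l+(\omega\cdot\al)s$, so that $D_\al l=0$. The second summand contributes the last error term. The first contributes $h=2l\phi$, where $\phi$ solves the equation of Lemma \ref{sign} with zero data. By Duhamel's formula and Lemma \ref{dich},
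\[
\mu^2\Lambda_\mu\boldsymbol\phi(-\mu)=\int_\mu^1\theta^2\mc S(\theta)\big(0,\partial_s^2F(-1,\cdot)\big)\frac{d\theta}\theta=\gamma_0\log\mu\;\mb F_s+\mb k+o(1)
\]
as $\mu\to0$. Here $\gamma_0=-p_2(0,\partial_s^2F(-1,\cdot))$ and $\mb k\in\mb X_{2R}^\circ$. This gives \eqref{drift}, apart from the sign of $\gamma_0$.

The functions $\mu^4\phi(\mu t,\mu^2s)-\gamma_0\log\mu\,\partial_sF(t,s)$ solve the same equation as $\phi$. They converge to a solution of the form required in Lemma \ref{sign}, so $\gamma_0>0$.
\end{proof}

\section{Nonlinear theory}\label{S6}

\subsection{Modulation of the frame}
For small $\ell\in\R^d$ with $\al\cdot\ell=0$, the vector $\al_i'=(1+\ell_i)\al_i$ is again a frame. Let $\mc G_\ell\mb u$ be the expression of $\mb u$ in the new variables $z_i'=(1+\ell_i)z_i$. As a map from $\mb X_{2R}$ to $\mb X_R$, the operator $\mc G_\ell$ depends smoothly on $\ell$, uniformly with respect to $|\cdot|_\infty$. Its derivative at $\ell=0$ sends $\mb F$ to $-(\ell\cdot z)\mb F_s$.

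We define one step $(\al,\mb v)\mapsto(\al',\mb v')$ of the modulated evolution by
\begin{equation}\label{step}
\ell_i=q_i^\al(\mb v)-\gamma\big(\al_i-|\al|_2^2\big),\qquad\mb F+\mb v'=\mc G_\ell\,\mc E_\al(\mb F+\mb v).
\end{equation}
This map commutes with permutations of the indices, and $(\ba,\mb F_d-\mb F)$ is a fixed point. We call $(\al,\mb v)$ \emph{admissible} if $|\al|_\infty,\|\mb v\|\le\delta$, where $\delta$ is sufficiently small in terms of $\mu$.

\begin{lemma}\label{lip}
For admissible pairs,
\[
\|\mb v'-\tilde{\mb v}'-M_\al(\mb v-\tilde{\mb v})\|\le C\mu^\eta\|\mb v-\tilde{\mb v}\|+C|\al-\tilde\al|_1 .
\]
If $\mb v=0$, then $\|\mb v'\|\le C_\mu|\al|_\infty$.
\end{lemma}
\begin{proof}
Put $\omega=\al-\tilde\al$. We ignore errors of size $C_\mu\delta(\|\mb v-\tilde{\mb v}\|+|\omega|_1)$, which are acceptable for small $\delta$. Then $\ell-\tilde\ell=q^\al(\mb v-\tilde{\mb v})-\gamma\omega$, and by Lemma \ref{finite}
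\[
\mb v'-\tilde{\mb v}'=\Lambda_\mu\mb h(-\mu)-\big((\ell-\tilde\ell)\cdot z\big)\mb F_s,
\]
with $h$ as in \eqref{lin}. By Proposition \ref{linear}, the terms containing $q^\al$ and $\gamma$ cancel. The last claim follows directly from Lemma \ref{finite}.
\end{proof}

A \emph{controlled orbit} is a real sequence $(\al^n,\mb v_n)$ such that $\al^{n+1}=(\al^n)'$ and $\mb v_{n+1}-\mb v_n'$ is a function of $s$ alone.

\begin{lemma}\label{round}
Let $\mu$ be small, and consider a controlled orbit with $|\al^0|_\infty\le\delta/2$. If $\|\mb v_n\|\le\delta$ for $n\le N$, then $|\al^n|_\infty\le2|\al^0|_\infty$ for $n\le N+1$. If $N=\infty$, then $\al^n\to\ba$ exponentially.
\end{lemma}
\begin{proof}
By induction, we may assume that the pairs with $n\le N$ are admissible. Fix $j\ne k$, let $\sigma$ exchange these two indices, and put
\[
\Omega=\log(\al_j/\al_k),\qquad\omega=|\al_j-\al_k|,\qquad H=\|\mb v-\sigma\mb v\| .
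\]
Note that the control does not affect $H$. We apply Lemma \ref{lip} with $(\tilde\al,\tilde{\mb v})=(\sigma\al,\sigma\mb v)$. Since $M_\al(\mb v-\sigma\mb v)=(M_\al-M_{\sigma\al})\mb v=O_\mu(\delta\omega)$ and $q_k^\al(\mb v)=q_j^{\sigma\al}(\sigma\mb v)$, we get
\[
H'\le\tfrac12H+C_1\omega,\qquad|\ell_j-\ell_k+\gamma(\al_j-\al_k)|\le C_1(H+\omega),
\]
with $C_1$ independent of $\mu$. Furthermore, $\Omega'=\Omega+\chi(\ell_j-\ell_k)$ for some $\chi\in[\frac12,2]$, and $2\gamma\omega\le2\gamma\delta|\Omega|\le|\Omega|$. Therefore
\[
|\Omega'|\le|\Omega|-\tfrac\gamma2\omega+2C_1(H+\omega).
\]
Since $\gamma_0>0$, we can choose $\mu$ so small that $\gamma\ge2+4C_1+16C_1^2$. Then $\mc V=|\Omega|+8C_1H$ satisfies
\begin{equation}\label{lyap}
\mc V'\le\mc V-\omega-2C_1H .
\end{equation}

We have $H\le2\delta$ and $|\Omega'-\Omega|\le C_\mu\delta$. If $\Omega$ is positive at all steps up to $n$, we use \eqref{lyap} from step zero. Otherwise we use it from the last step at which $\Omega\le0$. In both cases, for small $\delta$,
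\[
\Omega_n\le\max(\Omega_0,0)+\log2 .
\]
Hence $\al^n_k/\al_j^n\ge\frac12\min(1,\al_k^0/\al_j^0)\ge\al_k^0/(2|\al^0|_\infty)$. Summing over $k$ gives $\al_j^n\le2|\al^0|_\infty$.

If $N=\infty$, all ratios $\al_j^n/\al_k^n$ are bounded. So $\omega\ge c'|\Omega|$ for some $c'>0$ depending on $\al^0$, and \eqref{lyap} shows that $\mc V$ decays exponentially.
\end{proof}

\subsection{Proof of Proposition \ref{crit}}
We adjust $\beta$ and $T$ to suppress the two growing modes. Write $p^\al=(p_2^\al,p_1^\al)$. We have $\partial_T\Lambda_T\mb F|_{T=1}=\mb F_t$, so near $(0,1)$ the map
\[
(\beta,T)\mapsto p^\al(\mb v_0),\qquad\mb v_0=\Lambda_T\mb u_\beta(0)-\mb F,
\]
is $C^1$-close to $(\beta,T-1)$, and its value at $(0,1)$ is $O(\varepsilon_0)$. For a large absolute constant $C_2$, it therefore has a continuous inverse on the square $Q=\{|y|_\infty\le\beta_0/C_2\}$, along which $|\beta|<\beta_0$ and $\|\mb v_0\|\le\beta_0$.

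Given $(y_n)_{n\ge0}\in Q^{\mathbb N_0}$, we determine $(\beta,T)$ by $p^\al(\mb v_0)=y_0$. We obtain $\mb v_{n+1}$ by adding to $\mb v_n'$ the combination of $\mb F_s$ and $\mb F_t$ for which $p^{\al^{n+1}}(\mb v_{n+1})=y_{n+1}$. This is a controlled orbit. As long as $\|\mb v_n\|\le\beta_0$, Lemmas \ref{lip} and \ref{round} give $|\al^n|_\infty\le2\varepsilon_0$ and
\[
\mb v_n'=M_{\al^n}\mb v_n+\mb r_n,\qquad\|\mb r_n\|\le C\mu^\eta\beta_0+C_\mu\varepsilon_0 .
\]
Hence $\|\mb v_{n+1}\|\le C(|y_{n+1}|+\|\mb r_n\|)\le\beta_0$, and the construction continues for all $n$. The map
\[
(y_n)\mapsto\Big(\operatorname{diag}(\mu^2,\mu)\big(y_{n+1}-p^{\al^{n+1}}(\mb r_n)\big)\Big)
\]
sends $Q^{\mathbb N_0}$ to itself and is continuous in the product topology. By the Schauder--Tychonoff theorem it has a fixed point. There $p^{\al^{n+1}}(\mb v_n')=y_{n+1}$, so all controls vanish and we have a true solution. This defines $\beta_*$ and $T_*$.

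By Lemma \ref{round}, $|\al^n-\ba|_1\lesssim\rho^n$ for some $\rho<1$. Here and in the rest of this proof, implied constants may depend on $\al$. Let $\mb h_n=\mb F+\mb v_n-\mb F_d$. Lemma \ref{lip} gives
\[
\|\mb h_{n+1}-M_{\ba}\mb h_n\|\le C\mu^\eta\|\mb h_n\|+O(\rho^n).
\]
We estimate $p^{\ba}(\mb h_n)$ from step $n+1$ and the complementary part of $\mb h_n$ from step $n-1$. This yields
\[
\|\mb h_n\|\le\tfrac14\big(\|\mb h_{n-1}\|+\|\mb h_{n+1}\|\big)+O(\rho^n).
\]
As $\mb h_n$ is bounded, $\sup_{k\ge n}\|\mb h_k\|$ decays exponentially. \qed

\subsection{Proof of Proposition \ref{exit}}
Let $\ell^n$ be the changes of frame along the critical orbit. Then $\mb d_{n+1}=\mc D_n(\mb d_n)$, where
\[
\mc D_n(\mb d)=\mc G_{\ell^n}\big[\mc E_{\al^n}(\mb F+\mb v_n+\mb d)-\mc E_{\al^n}(\mb F+\mb v_n)\big].
\]
By Lemma \ref{finite} and \eqref{Sexp}, for arguments of norm at most $\delta/2$,
\begin{equation}\label{cone}
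\mc D_n(\mb d)-\mc D_n(\tilde{\mb d})=\mu^{-2}p_2^{\al^n}(\mb d-\tilde{\mb d})\mb F_s+O(\mu^{-1}\|\mb d-\tilde{\mb d}\|).
\end{equation}
Let $y_n=p_2^{\al^n}(\mb d_n)$. Initially $\mb d_0=(\beta-\beta_*)(\mb F_s+O(\beta_0))$. By \eqref{cone} and induction, as long as $\|\mb d_n\|\le\delta/2$,
\begin{equation}\label{cone2}
\mb d_n=y_n(\mb F_s+O(\mu)),\qquad\mu^{-7/4}\le y_{n+1}/y_n\le2\mu^{-2}.
\end{equation}
Fix $b_0\ll\mu^2\delta$, and let $m$ be the first index with $|y_m|\ge2b_0$. Then $m\gtrsim_\mu\log(b_0/\beta_0)$. We choose $b$ such that
\[
\mb g_n=\mb F(s+b\mu^{2(m-n)})-\mb F
\]
satisfies $p_2(\mb g_m)=y_m$. Since $p_2(\mb g_m)=b+O(b^2)$, the number $b$ has the sign of $\beta-\beta_*$, and $b_0\le|b|\le b_1:=8\mu^{-2}b_0$.

We have $\mb g_{n+1}=\mc E^0_{\al^n}(\mb F+\mb g_n)-\mb F$. The map $\mb d\mapsto\mc D_n(\mb d)-\mc E^0_{\al^n}(\mb F+\mb d)+\mb F$ is holomorphic, vanishes at zero, and has size $O_\mu(|\al^n|_\infty+\|\mb v_n\|)$. By the Schwarz lemma,
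\[
\|\mc D_n(\mb g_n)-\mb g_{n+1}\|\le C_\mu\Xi\,\mu^{3(m-n)/2}.
\]
Put $\mb h_n=\mb d_n-\mb g_n$. Using \eqref{cone}, we estimate $p_2^{\al^n}(\mb h_n)$ from step $n+1$ and the complementary part from step $n-1$. For $1\le n\le m$ this gives
\[
\|\mb h_n\|\le C\mu^2\|\mb h_{n+1}\|+C\mu^{-1}\|\mb h_{n-1}\|+C_\mu\Xi\,\mu^{3(m-n)/2},
\]
where the first term is absent for $n=m$. Also $\|\mb h_0\|\le C_\mu\mu^{7m/4}$ by \eqref{cone2}. We multiply by $\mu^{-3(m-n)/2}$ and take the maximum over $n$. The first two terms then carry a factor $C\mu^{1/2}$ and are absorbed, which proves \eqref{exitest}.

It remains to determine $L$. The derivative $\mc L$ of $\mc E_{\ba}$ at $\mb F_d$ equals $\mc S_{\ba}(\mu)+O_\mu(1/d)$. By \eqref{Sexp}, $\mu^{-2}$ is a simple eigenvalue of $\mc S_{\ba}(\mu)$, with left eigenvector $p_2^{\ba}$, and on the kernel of $p_2^{\ba}$ the operator has norm $O(\mu^{-1})$. So $\mc L$ has a simple real eigenvalue $\mu^{-\la_d}$ with $\la_d=2+O_\mu(1/d)$, and a left eigenvector $p^*=p_2^{\ba}+O_\mu(1/d)$. This defines $\la_d$ independently of the family.

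By \eqref{cone2}, $p^*(\mb d_n)/y_n\in[\frac12,2]$. By Proposition \ref{crit}, with $\rho<1$ and constants depending on the family,
\[
p^*(\mb d_{n+1})=\mu^{-\la_d}p^*(\mb d_n)\big(1+O(\rho^n+|y_n|)\big).
\]
The factors are bounded above and below by \eqref{cone2}, and $\sum_{n<m}(\rho^n+|y_n|)$ is bounded. Thus $|y_m|\simeq\mu^{-m\la_d}|\beta-\beta_*|$, that is, $L\simeq|\beta-\beta_*|^{1/\la_d}$. \qed

\section{Supercritical data -- ODE blowup}\label{S7}

From now on, constants may depend on $\mu$, $b_0$ and $b_1$. We need a basin of attraction for ODE blowup that is uniform in the dimension.

\begin{lemma}\label{ODE}
There is $\delta'>0$ with the following property. Let $|\al|_\infty\le\delta'$, and let real data at $t=-1$ lie within $\delta'$ of $(6,12)$ in $\mb X_{2R}$. Then the solution blows up at $(T,0)$ with $|T|\le\frac12$, and $\theta^2u(T-\theta,\theta\,\cdot)\to6$ in $C^\infty(\overline{\mathbb B_1})$.
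\end{lemma}
\begin{proof}
We replace $F$ by $6/t^2$. The Taylor coefficients of a mode now satisfy
\[
(n+1)f_{n+1}=(\nu-1)(\nu+6)f_n,\qquad\nu=2n+\la,
\]
so the series converges only if it terminates. For $\Re\la\ge0$ this forces $\la=1$ and $f$ constant. The derivative in $\la$ of the formal solution has $f_1=7$ and $(n+1)f_{n+1}=2n(2n+7)f_n$. It diverges, so there is no Jordan chain.

The proofs of Lemma \ref{dich} and \eqref{Sexp} now give $\mc S_\al(\mu')=(\mu')^{-1}\Pi_\al+O((\mu')^{\eta'})$ for small $\mu'$ and some $\eta'>0$. Here $\Pi_\al$ is a uniformly bounded projection onto the span of $\partial_T\Lambda_T(6,12)|_{T=1}$. The pair $(6,12)$ is a fixed point of the rescaled evolution in every frame. Hence the proof of Proposition \ref{crit} applies, with the blowup time as the only parameter and with no change of frame. It gives convergence to $(6,12)$ in $\mb X_R$ along a geometric sequence of times. Lemma \ref{finite} covers the intermediate times.
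\end{proof}

\begin{proposition}\label{super}
Statement \textup{(i)} and the first estimate in \textup{(iv)} of Theorem \ref{main} hold.
\end{proposition}
\begin{proof}
Let $\beta<\beta_*$, so that $b<0$. We take $T_*$ as the origin of time and rescale by $L$. By \eqref{exitest}, the data at $t=-1$ differ from $\mb F(s+b)$ by a quantity that tends to zero with $\beta_0$, uniformly in $d$.

Put $t_b=-\sqrt{|b|/c}$. At $t=t_b-\theta$ we have $s+b+ct^2=s+2c|t_b|\theta+c\theta^2$. Hence $\Lambda_\theta$ applied to the data of $F(t,s+b)$ at this time tends to $(6,12)$ in $\mb X_{2R}$ as $\theta\to0$, uniformly for $b_0\le|b|\le b_1$. Fix $\theta<\sqrt{b_0/c}$ such that the distance is at most $\delta'/2$.

Now apply Lemma \ref{finite} on $[-1,t_b-\theta]$, with $r=3R\theta^2$ and $r'=2R\theta^2$. For small $\beta_0$ and $\varepsilon_0$, the true solution then satisfies the hypotheses of Lemma \ref{ODE} after rescaling by $\theta$. So it blows up at a time in $[t_b-\theta/2,t_b+\theta/2]$. In the original variables, $T_*-T_\beta\simeq L$.
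\end{proof}

\section{Subcritical data -- Regularity beyond the critical time}\label{S8}

As $\beta\downarrow\beta_*$, a fixed neighborhood of the singular point exhausts all of space-time after rescaling by $L$. Finite-time estimates are therefore not enough. We show that the rescaled solutions converge to a radial solution $w$, and that $w$ is global and stable. In this section we take $T_*$ as the origin of time and write $s=|x|^2/(2d)$.

\subsection{Limits of subcritical solutions}
Let $r_0=R\mu^2$ and $u^0(t,x)=F_d(t,s+b)$. In the round frame, $\Delta=\partial_s+\frac{2s}d\partial_s^2$ on radial functions. Therefore
\begin{equation}\label{res}
\Box u^0=(u^0)^2+\frac{2b}d\,\partial_s^2u^0 .
\end{equation}

\begin{lemma}\label{limit}
Every sequence $\beta\downarrow\beta_*$ has a subsequence along which $b$ converges and $L^2u_\beta(Lt,Lx)$ converges smoothly on $\{t\le-1,\ |x|\le20|t|\}$. The limit $w$ is a radial solution defined for $t\le-1$, $s\le r_0t^2$. With the limiting value of $b$,
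\begin{equation}\label{local}
\|\Lambda_\theta(\mb w-\mb u^0)(-\theta)\|_{r_0}\le Cd^{-1}\theta^{-3/2},\qquad\theta\ge1 .
\end{equation}
\end{lemma}
\begin{proof}
For $1\le n\le m$, the states $\mb F+\mb v_n+\mb d_n$ are bounded in $\mb X_{3R/2}$. For fixed $d$, this space embeds compactly in $\mb X_R$. Since $m\to\infty$ and $\al^n\to\ba$, a diagonal argument gives limits $\mb w_k$ of the states with $n=m-k$, and $\mb w_k=\mc E_{\ba}(\mb w_{k+1})$.

By Proposition \ref{crit}, $\limsup\Xi\le C/d$. So \eqref{exitest} yields
\[
\|\mb w_k-\mb F_d(s+b\mu^{2k})\|\le Cd^{-1}\mu^{3k/2}.
\]
This is \eqref{local} for $\theta=\mu^{-k}$. The intermediate times follow from \eqref{gron} and \eqref{res}.

Let $N_k=\|\mb w_k-\mb w_k(s\ba)\|$. The map $\mc E_{\ba}$ preserves functions of $s$, and $M_{\ba}$ annihilates $\mb w_k-\mb w_k(s\ba)$. By Lemma \ref{finite} and \eqref{Sexp}, $N_k\le C'N_{k+1}$ with $C'$ independent of $\mu$. Since $N_k\lesssim\mu^{3k/2}$ and $\mu$ is small, all $N_k$ vanish.
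\end{proof}

\subsection{Estimates on the whole space}
Write $f(x)=\int e^{ik\cdot x}\hat f(k)\,dk$, and for $\ka>0$ set
\[
[f](\ka)=|\mathbb S^{d-1}|^{1/2}\ka^{d-1}\|\hat f(\ka\,\cdot)\|_{L^2(\mathbb S^{d-1})}.
\]
For radial $f$ we have $[f]=|\tilde f|$, where $\tilde f=|\mathbb S^{d-1}|\ka^{d-1}\hat f$. Let $|\cdot|_*$ be the norm of $L^2(d\ka/\ka)$ and let $\varpi=\ka^{-1}\jb\ka^3$. We define
\[
\|f\|_{\mc H}=|\varpi[f]|_*,\qquad\|f\|_{\mc H'}=|\ka^{-1}\varpi[f]|_*,\qquad\|\mb f\|_{\mb H}=\|f_1\|_{\mc H}+\|f_2\|_{\mc H'} .
\]
Thus $\mc H$ is $\dot H^{d/2-2}\cap\dot H^{d/2+1}$, normalized so that $\|f\|_{L^\infty}\le\int[f]\,d\ka\le C\|f\|_{\mc H}$. The lower Sobolev index is the scaling critical one.

Let $\Theta$ be the first coordinate of a uniform point on $\mathbb S^{d-1}$. Its density $\pi_d$ is proportional to $(1-\Theta^2)^{(d-3)/2}$. For fixed $N$, we have $\E(1-|\Theta|)^{-N}\to1$ as $d\to\infty$. For radial functions, $\widetilde{fg}=\tilde f\star\tilde g$ is the image of $\tilde f(\ka_1)\tilde g(\ka_2)\pi_d(\Theta)$ under the map $\ka=(\ka_1^2+\ka_2^2+2\Theta\ka_1\ka_2)^{1/2}$. In polar coordinates,
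\begin{equation}\label{star}
\tilde f\star\tilde g\,(\ka)=\E\int_0^{\pi/2}\tilde f(\ka_1)\tilde g(\ka_2)\frac{\ka\,d\phi}{D^2},\qquad(\ka_1,\ka_2)=\frac\ka D(\cos\phi,\sin\phi),
\end{equation}
where $D^2=1+\Theta\sin2\phi\in[1-|\Theta|,2]$. If only $V$ is radial, Minkowski's inequality on the rotation group gives $[Vf]\le|\tilde V|\star[f]$.

Let $\xi$ be the mean of the squares of $d$ independent standard Gaussians. Writing $(s+\sigma)^{-j}$ as a superposition of Gaussians, we find for large $d$ that
\begin{equation}\label{gauss}
\widetilde{(s+\sigma)^{-j}}=\frac{2\ka^{2j-1}}{(j-1)!}\,\E\big[\xi^{-j}e^{-\sigma\ka^2/\xi}\big]\le C_{j,N}\,\ka^{2j-1}\jb{\sqrt\sigma\ka}^{-N}.
\end{equation}

\begin{lemma}\label{prod}
For large $d$ we have $\|fg\|_{\mc H'}\le C\|f\|_{\mc H}\|g\|_{\mc H}$. Moreover, let $\vartheta\ge1$, and let $V$ be radial with
\begin{equation}\label{V}
|\tilde V|\le K\ka\jb{\ka\vartheta}^{-8}.
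\end{equation}
Put $\nu=\ka^{1/2}\jb{\ka\vartheta}^{-1}$ and $\varpi_A=\varpi\,e^{-A\arctan(\ka\vartheta)}$ for $A\ge0$. Then, for $d\ge d(A)$ and with $C$ independent of $A$,
\begin{equation}\label{pot}
\big|\nu^{-1}\ka^{-1}\varpi_A[Vf]\big|_*\le CK\big|\nu\varpi_A[f]\big|_* .
\end{equation}
\end{lemma}
\begin{proof}
Define a radial function $W$ by $\tilde W=\ka^3\jb\ka^{-6}$, so that $\|f\|_{\mc H}^2=\int|\hat f|^2/\hat W\,dk$. In \eqref{star}, the larger of $\ka_1,\ka_2$ is comparable to $\ka$ up to a power of $1-|\Theta|$. Hence $\tilde W\star\tilde W\le C\ka^2\tilde W$. The first claim follows by integrating the Cauchy--Schwarz inequality
\[
|\hat f*\hat g|^2\le(\hat W*\hat W)\Big(\frac{|\hat f|^2}{\hat W}*\frac{|\hat g|^2}{\hat W}\Big).
\]

For \eqref{pot}, note that $|\ka-\ka_2|\le\ka_1$ and $\ka_2\le\ka/D$. The second inequality gives $e^{A\arctan(\ka_2\vartheta)-A\arctan(\ka\vartheta)}\le(1-|\Theta|)^{-A/2}$. By \eqref{star}, the function on the left of \eqref{pot} is therefore at most $\E\int G\cdot(\nu\varpi_A[f])(\ka_2)\,d\phi$, where
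\[
G=CK(1-|\Theta|)^{-A/2-2}\cos\phi\;\jb{\ka\vartheta}^2\jb{\ka\vartheta\cos\phi}^{-4}.
\]
The integral $\int G\,d\phi$ is at most $CK(1-|\Theta|)^{-A/2-4}$, both at fixed $\ka$ and at fixed $\ka_2$. For the latter, use that $\ka$ and $\ka_2$ are comparable when $\phi\ge\pi/4$, and that $G$ is bounded in $\ka$ when $\phi\le\pi/4$. Now apply Schur's test for each $\Theta$ and take the expectation.
\end{proof}

Let $P_j$ be the projection onto $2^j\le|k|<2^{j+1}$. On an interval $J$ with left endpoint $t_0$, we put
\[
\|G\|_{Z'(J)}^2=\sum_j\|P_jG\|^2_{L^1(J,\mc H')},\qquad\|v\|_{Z(J)}=\|\mb v(t_0)\|_{\mb H}+\|\Box v\|_{Z'(J)} .
\]
The energy inequality gives $\sum_j\sup_J\|P_j\mb v\|_{\mb H}^2\le C\|v\|_{Z(J)}^2$.

\begin{lemma}\label{forward}
Let $J\subset[-1,\infty)$, and let $V(t)$ satisfy \eqref{V} with $\vartheta=t+2$. For $d\ge d(K)$, any solution $\mb v\in C(J,\mb H)$ of $\Box v=Vv+G$ obeys
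\[
\|v\|_{Z(J)}\le C_K\big(\|\mb v(t_0)\|_{\mb H}+\|G\|_{Z'(J)}\big).
\]
\end{lemma}
\begin{proof}
We may assume that $J$ is compact. Let $E=([v]^2+\ka^{-2}[\partial_tv]^2)^{1/2}$, so that $\partial_tE\le\ka^{-1}[\Box v]$. Since $\partial_t\varpi_A=-A\nu^2\varpi_A$, estimate \eqref{pot} yields
\[
\tfrac12\partial_t|\varpi_AE|_*^2+(A-CK)|\nu\varpi_AE|_*^2\le\int\varpi^2E\,\ka^{-1}[G]\,\frac{d\ka}\ka .
\]
Choose $A=CK+1$. Then $\varpi_A\simeq_K\varpi$, and $Y^2=\int_J|\nu\varpi E|_*^2dt$ satisfies
\[
Y^2\le C_K\big(\|\mb v(t_0)\|^2_{\mb H}+\|v\|_Z\|G\|_{Z'}\big).
\]
As $\int\nu^2dt\le\pi/2$, the Cauchy--Schwarz inequality in $t$ and \eqref{pot} give $\|Vv\|_{Z'}\le C_KY$. Combining the two bounds proves the lemma.
\end{proof}

\begin{lemma}\label{bil}
For large $d$ and radial $v_1,v_2$,
\begin{equation}\label{bil1}
\|v_1v_2\|_{Z'(J)}\le Cd^{3/4}\|v_1\|_{Z(J)}\|v_2\|_{Z(J)} .
\end{equation}
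Without symmetry, there is a norm $\|v\|_{S(J)}\le C_d\|v\|_{Z(J)}$, whose square is an integral over $J$, such that
\begin{equation}\label{bil2}
\|v_1v_2\|_{Z'(J)}\le C_d\|v_1\|_{S(J)}\|v_2\|_{S(J)} .
\end{equation}
\end{lemma}

The proof is given in Appendix \ref{App}. What matters is that the loss $d^{3/4}$ is smaller than the gain $1/d$ in \eqref{res}. The next lemma transfers the local estimate \eqref{local} to the whole space.

\begin{lemma}\label{ehr}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for all large $d$, all radial $f\in\mc H$ and all $V=2F_d(-1,s+b')$ with $0\le b'\le1$,
\[
\|Vf\|_{\mc H'}\le\epsilon\|f\|_{\mc H}+C_\epsilon\sup_{s\le r_0}|f| .
\]
\end{lemma}
\begin{proof}
By \eqref{gauss}, the functions $V$, $x\cdot\nabla V$ and $sV-2a_d$ satisfy \eqref{V} with $\vartheta=1$. If the lemma fails, there are $d_j\to\infty$, potentials $V_j$ and radial $f_j$ with $\|f_j\|_{\mc H}=1$, $\|V_jf_j\|_{\mc H'}\ge\epsilon$ and $\sup_{s\le r_0}|f_j|\to0$.

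The spherical mean of $e^{ik\cdot x}$ is bounded by one and converges to $e^{-\ka^2s}$ locally uniformly as $d\to\infty$. By uniqueness for the Laplace transform, we deduce the following. If $\jb\ka\tilde g_j$ is bounded in $L^2(d\ka)$ and $g_j\to0$ pointwise for $0\le s\le r_0$, then $\tilde g_j\rightharpoonup0$. In particular, $\tilde f_j\rightharpoonup0$.

Let $\tilde f_j^I$ be the restriction of $\tilde f_j$ to a compact interval $I\subset(0,\infty)$, and let $g_j=V_jf_j^I$. The weight $\nu$ vanishes at $0$ and at $\infty$. So by \eqref{pot} we can choose $I$ such that the frequencies of $g_j$ in $I$ have $\mc H'$-norm at least $\epsilon/2$. On the other hand, $f_j^I\to0$ pointwise in $s$, and hence so does $g_j$. By \eqref{pot} and the previous paragraph, $\tilde g_j\rightharpoonup0$.

It remains to see that $\tilde g_j$ is precompact in $L^2(I)$. For radial $f$,
\[
x\cdot\nabla(Vf)=(x\cdot\nabla V)f+2sV\partial_sf,\qquad\partial_sf(x)=d\int_0^1(\Delta f)(\rho x)\rho^{d-1}d\rho .
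\]
Dilation by $\rho\le1$ has norm at most $\rho^{-2}$ on $\mc H$, so $\|\partial_sf_j^I\|_{\mc H}\le C_I$. The operator $x\cdot\nabla$ acts on $\tilde g$ as $-\partial_\ka\ka$. Thus \eqref{pot} bounds $\tilde g_j$ in $H^1(I)$. It follows that $\tilde g_j\to0$ in $L^2(I)$, a contradiction.
\end{proof}

\subsection{The exterior region}
In this subsection, constants depend on $d$ and on the family. For a solution $u$ we set
\[
E_u(\theta)=\|\Lambda_\theta(\mb u-\mb u^*)(-\theta)\|_{H^d\times H^{d-1}(\mathbb B_{20})}.
\]
Propositions \ref{crit} and \ref{exit} and Lemma \ref{limit} give, for some $\eta'>0$,
\begin{equation}\label{E}
E_{u_\beta}(\theta)\lesssim\theta^{\eta'}+(L/\theta)^{3/2}\quad(L\le\theta\le T_*),\qquad E_w(\theta)\lesssim\theta^{-3/2}\quad(\theta\ge1).
\end{equation}

The solution $u^*$ is smooth away from the space-time origin. So if $E_u(\theta)$ is small, energy estimates and finite speed of propagation extend $u$ to $[-\theta,0]\times\{3\theta\le|x|\le9\theta\}$. There, after rescaling, $\mb u-\mb u^*$ is $O(E_u(\theta))$ in $H^d\times H^{d-1}$ and depends continuously on the data.

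We use this for $\theta=2^j\theta_1$, $j\ge0$, together with a dyadic partition of unity. If all the $E_u(2^j\theta_1)$ are small, then $u$ extends to time $-\theta_1$ and
\begin{equation}\label{ext}
\|\Lambda_{\theta_1}(\mb u-\mb u^*)(-\theta_1)\|_{\mb H}\lesssim\sum_{j\ge0}E_u(2^j\theta_1).
\end{equation}
Here the $j$-th term controls the piece at $|x|\simeq2^j\theta_1$. If $\mb u-\mb u^*$ is multiplied by a cutoff to $|x|\le4\varrho$, only the terms with $2^j\theta_1\le2\varrho$ are needed.

\subsection{Global existence and stability of the limit}
\begin{proposition}\label{w}
If $d$ is sufficiently large, every limit $w$ from Lemma \ref{limit} extends to a smooth solution on $\R^{1+d}$. For each $K\ge1$ there are $\epsilon_w,C_w>0$ with the following property. Smooth data at $t=-K$ within $\epsilon_w$ of $\mb w(-K)$ in $\mb H$ give a smooth solution on $[-K,\infty)\times\R^d$. It is bounded by $C_w$ and tends to zero uniformly as $t\to\infty$.
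\end{proposition}
\begin{proof}
By \eqref{res}, the difference $v=w-u^0$ solves
\begin{equation}\label{veq}
\Box v=2u^0v+v^2-\frac{2b}d\,\partial_s^2u^0 .
\end{equation}
By Lemma \ref{prod} and \eqref{gauss}, this equation is locally well-posed in $\mb H$, and solutions continue as long as their norm is bounded. Since $\mc H\subset L^\infty$, smoothness persists.

\emph{The interval $(-\infty,-1]$.} Let $n(\theta)=\|\Lambda_\theta\mb v(-\theta)\|_{\mb H}$. By \eqref{E} and \eqref{ext}, $w$ is defined on all of $\R^d$ for large $\theta$, and $n(\theta)\le C_d\theta^{-3/2}$ there. In the unscaled variables, $n(\theta)$ is the norm with weight $\ka^{-1}\jb{\ka\theta}^3$, which decreases forward in time. We apply Duhamel's formula from $t=-\infty$ and estimate the right side of \eqref{veq} by Lemma \ref{ehr}, \eqref{local}, Lemma \ref{prod} and \eqref{gauss}. This gives
\[
n(\theta)\le\int_\theta^\infty\Big(C\epsilon\,n(\theta')+Cn(\theta')^2+C_\epsilon d^{-1}(\theta')^{-3/2}\Big)\frac{d\theta'}{\theta'},
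\]
with constants independent of $d$. We fix $\epsilon$ small. A continuity argument for $\sup_{\theta'\ge\theta}(\theta')^{3/2}n(\theta')$, starting from large $\theta$, then extends $w$ up to $t=-1$ and shows that $\|\mb v(-1)\|_{\mb H}\le C/d$.

\emph{The interval $[-1,\infty)$.} Here $b+c_dt^2\simeq\vartheta^2$, where $\vartheta=t+2$. By \eqref{gauss}, $V=2u^0$ satisfies \eqref{V} uniformly in $d$, and $\|\partial_s^2u^0\|_{\mc H'}\le C\vartheta^{-3}$. Lemma \ref{forward} and \eqref{bil1} give, on any interval $[-1,t_1]$ of existence,
\[
\|v\|_Z\le C\big(d^{-1}+d^{3/4}\|v\|_Z^2\big).
\]
For large $d$, continuity yields $\|v\|_Z\le C/d$. Hence $w$ is global.

\emph{Stability.} Now fix $d$. On $[-K,-1]$ we use continuous dependence on the data. For $t\ge-1$, a perturbation $h$ of $w$ solves $\Box h=2u^0h+2vh+h^2$. Split $[-1,\infty)$ into finitely many intervals $J$ on which $\|v\|_{S(J)}$ is small. On each of them, Lemma \ref{forward} and \eqref{bil2} give
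\[
\|h\|_{Z(J)}\le C\|\mb h(t_0)\|_{\mb H}+C_d\|h\|_{Z(J)}^2 .
\]
So small perturbations are global and bounded in $Z$. In particular, $v+h$ is asymptotic in $\mb H$ to a free wave. By density, free waves with data in $\mb H$ tend to zero uniformly, and so does $u^0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Statement (ii) follows from Proposition \ref{crit}, with Lemma \ref{finite} for the intermediate times. Statement (i) and the first half of (iv) are Proposition \ref{super}. For $\beta$ near $\beta_*$, \eqref{exitest} gives $u_\beta(-L,0)\simeq L^{-2}$. It remains to find $\varrho$ and $C$ such that, for $0<\beta-\beta_*<\varrho$, the solution $u_\beta$ is smooth and bounded by $CL^{-2}$ on the cone $\{|x|\le\varrho-t\}$.

If there are no such constants, then the claim fails with $\varrho=1/j$ and $C=j$ for some $\beta_j\downarrow\beta_*$. Pass to a subsequence with limit $w$. By \eqref{E}, we can fix $K$ large and $\varrho$ small such that the exterior estimates apply to $u_{\beta_j}$ for $KL\le\theta\le2\varrho$. The solution is then smooth and $O(L^{-2})$ on the part of the cone with $t\le-KL$.

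Let $\chi$ be a cutoff at scale $\varrho$ that equals one on $\mathbb B_{2\varrho}$ and vanishes outside $\mathbb B_{4\varrho}$. Consider the data
\[
\mb u^*(-K)+\Lambda_L\big[\chi\,(\mb u_{\beta_j}-\mb u^*)(-KL)\big].
\]
Each dyadic piece converges to the corresponding piece of $\mb w(-K)$. By \eqref{E} and \eqref{ext}, the distance to $\mb w(-K)$ in $\mb H$ is therefore at most $C\varrho^{\eta'}+o(1)$ as $j\to\infty$. After decreasing $\varrho$, Proposition \ref{w} applies for all large $j$. By finite speed of propagation, $u_{\beta_j}$ is smooth and bounded by $C_wL^{-2}$ on the rest of the cone. This contradicts the choice of $\beta_j$. \qed

\subsection{Proof of Theorem \ref{global}}
For large $d$, Theorem \ref{main} applies with $\al=\ba$ and $\mb f_\beta=(\mb F_d-\mb F)(s+\beta)$. In Proposition \ref{crit} we can take $\beta_*=0$, $T_*=1$ and $\mb v_n=\mb F_d-\mb F$. This settles the case $\beta\le0$.

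For $\beta>0$, the term $\theta^{\eta'}$ in \eqref{E} is absent. On the annuli $|x|\simeq2^j\ge1$, the rescaled initial data differ from those of $u^*$ by $O(\beta4^{-j})$, and the exterior estimates apply there as well. So no cutoff is needed in the preceding proof, and $\Lambda_L\mb u_{\beta_j}(-KL)\to\mb w(-K)$ in $\mb H$ along a subsequence. By Proposition \ref{w} and the same contradiction argument, $u_\beta$ is global and decays for all small $\beta>0$. \qed

\appendix
\section{Proof of Lemma \ref{bil}}\label{App}

We first prove \eqref{bil1}. By Duhamel's formula, $P_iv$ is a superposition of time-truncated free waves, with total weight at most $C\|P_iv\|_Z$. By Minkowski's inequality, it suffices to consider $\tilde v_1=e^{\pm it\ka}f_1$ and $\tilde v_2=e^{\pm it\ka}f_2$, with independent signs and with frequencies in dyadic blocks $i\le j$. We rescale so that $f_1$ is supported in $[1,2]$ and $f_2$ in $[N,2N]$, where $N=2^{j-i}$. We claim that
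\begin{equation}\label{A1}
\int_\R\big\|(N/\ka)^4\,\tilde v_1\star\tilde v_2\big\|_{L^2(d\ka)}dt\le Cd^{3/4}\|f_1\|_{L^2}\|f_2\|_{L^2}.
\end{equation}
The product has frequencies at most $4N$. Restoring the weights and the scale, \eqref{A1} gives, for $l\le j+2$,
\[
\|P_l(P_iv_1\,P_jv_2)\|_{L^1\mc H'}\le Cd^{3/4}\,2^{i-j}\,2^{3(l-j)/2}\|P_iv_1\|_Z\|P_jv_2\|_Z .
\]
Summation by Young's inequality then yields \eqref{bil1}.

To prove \eqref{A1}, write $\tilde v_1\star\tilde v_2(\ka)=\iint\mc K\,\tilde v_1(\ka_1)\tilde v_2(\ka_2)\,d\ka_1d\ka_2$, where
\[
\mc K=\frac\ka{\ka_1\ka_2}\pi_d(\Theta),\qquad\Theta=\frac{\ka^2-\ka_1^2-\ka_2^2}{2\ka_1\ka_2}.
\]
Split $f_2=\sum_nf_{2,n}$ into pieces supported in unit intervals. Let $\mc K_n$ be $\mc K$ multiplied by smooth cutoffs in $\ka_1$ and $\ka_2$ that equal one on the supports of $f_1$ and $f_{2,n}$.

On the support of $\mc K_n$, the derivatives $\partial_{\ka_1}\Theta$, $\partial_{\ka_2}\Theta$ and $\partial_{\ka_1}\partial_{\ka_2}\Theta$ are bounded. Moreover, $\ka/(\ka_1\ka_2)\le C$ and $N/\ka\le C(1-|\Theta|)^{-1/2}$. For $k\le2$ and large $d$,
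\[
\int(1-|\Theta|)^{-4}|\pi_d^{(k)}(\Theta)|^2d\Theta\le Cd^{k+1/2}.
\]
Changing variables from $\ka$ to $\Theta$, we obtain
\[
\big\|(N/\ka)^4(1-d^{-1/2}\partial_{\ka_1})(1-d^{-1/2}\partial_{\ka_2})\mc K_n\big\|_{L^2(d\ka\,d\ka_1d\ka_2)}\le Cd^{1/4}.
\]
Let $\Gamma=(1+d^{-1/2}\partial_\ka)^{-1}$ on $L^2(\R)$. Integration by parts and the Cauchy--Schwarz inequality give
\[
\big\|(N/\ka)^4\,\tilde v_1\star\tilde v_{2,n}\big\|_{L^2}\le Cd^{1/4}\|\Gamma\tilde v_1(t)\|_{L^2}\|\Gamma\tilde v_{2,n}(t)\|_{L^2}.
\]
By Plancherel's theorem,
\[
\int_\R\|\Gamma(e^{\pm it\ka}f)\|_{L^2}^2dt=\|f\|_{L^2}^2\int_\R\frac{dy}{1+y^2/d}=\pi\sqrt d\,\|f\|_{L^2}^2 .
\]
Since $|\ka-\ka_2|\le2$, the supports of the outputs for different $n$ have bounded overlap. Summing the squares in $n$ and applying the Cauchy--Schwarz inequality in $t$ proves \eqref{A1}.

For \eqref{bil2} we use the Strichartz estimate of Keel and Tao \cite{KT}. It states that for $d\ge4$ and $\frac{2(d-1)}{d-3}\le q<\infty$,
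\[
\|e^{it|\nabla|}P_jf\|_{L^2_tL^q_x}\le C_d\,2^{j(\frac d2-\frac dq-\frac12)}\|P_jf\|_{L^2}.
\]
Let $q_1=\frac{2(d-1)}{d-3}$ and $q_2=d-1$, so that $\frac1{q_1}+\frac1{q_2}=\frac12$. Define
\[
\|v\|_{S(J)}^2=\sum_j\mathfrak s_j(v)^2,\qquad\mathfrak s_j(v)^2=\sum_{q\in\{q_1,q_2\}}2^{2j(\frac dq-\frac32)}\jb{2^j}^6\|P_jv\|_{L^2(J,L^q)}^2 .
\]
Then $\|v\|_S\le C_d\|v\|_Z$. For $i\le j$, we place the low frequency factor in $L^2L^{q_2}$ and the high frequency factor in $L^2L^{q_1}$. H\"older's inequality gives, for $l\le j+2$,
\[
\|P_l(P_iv_1\,P_jv_2)\|_{L^1\mc H'}\le C_d\,2^{(i-j)\frac{d-3}{2(d-1)}}\,2^{(l-j)(\frac d2-3)}\,\mathfrak s_i(v_1)\,\mathfrak s_j(v_2).
\]
Young's inequality now yields \eqref{bil2}. \qed

\end{document}
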